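\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\cU{\mathcal U}
\newcommand\cF{\mathcal F}
\newcommand\cP{\mathcal P}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fh{\mathfrak h}
\newcommand\fk{\mathfrak k}

\begin{document}
\title[Cube complex groups beyond finite entropy]{The Poisson boundary of CAT(0) cube complex groups beyond finite entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a countable group $G$ act properly and non-elementarily on a finite-dimensional CAT(0) cube complex, and let $\mu$ be a generating probability measure on $G$. We show that the Roller boundary is a model of the Poisson boundary as soon as $\log\log(1/\mu(g))$ is $\mu$-integrable. In particular finite entropy alone suffices, and so does a finite logarithmic moment of the word length alone. More generally, it suffices that the tail of $\mu$ pass an integral test, whose threshold is $(\log\log t)/t$. For every group acting properly and cocompactly on an essential irreducible non-Euclidean complex the test is exact: any tail bound which fails it is satisfied by a measure whose Poisson boundary is strictly larger. Maximality is deduced from a covering theorem for sectors, which takes the place of the strip criterion.
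\end{abstract}

\maketitle

\section{Introduction}

Groups acting on CAT(0) cube complexes include free groups, right-angled Artin groups, many hyperbolic groups, and lattices in products of trees. For these groups the Roller boundary plays the part that the flag manifold plays for a lattice in a semisimple Lie group, and a basic question is whether it accounts for all bounded harmonic functions.

Nevo and Sageev \cite[\S 8]{NS} showed that it does when $G$ acts properly and cocompactly on an irreducible non-Euclidean complex and the measure $\mu$ has both finite entropy and finite logarithmic moment. Fern\'os \cite{F} extended this to proper non-elementary actions on finite-dimensional complexes, under the same two hypotheses on $\mu$. Both proofs use Kaimanovich's strip criterion \cite{K}. On the other hand, the random walk converges to the Roller boundary for every generating measure, by Fern\'os, L\'ecureux and Math\'eus \cite{FLM1}. The question therefore makes sense with no hypothesis on $\mu$. The closest results we know of are the following.
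\begin{enumerate}
\item Chawla, Forghani, Frisch and Tiozzo removed the moment condition, keeping finite entropy, for hyperbolic and acylindrically hyperbolic groups \cite{CFFT1}, and for Zariski-dense discrete subgroups of semisimple Lie groups \cite{CFFT2}. The first result bears on irreducible cube complexes through the contact graph (see \cite{FLM2}), but not on lattices in products.
\item On free \emph{semigroups}, Forghani and Tiozzo \cite{FT} showed that either of the two hypotheses suffices.
\item Some hypothesis is needed. Chawla and Frisch \cite{CF} constructed a measure on the free group whose Poisson boundary is strictly larger than the space of ends.
\end{enumerate}

Our goal is to find where maximality breaks down. Call a non-increasing function $\phi:[1,\infty)\to[0,1]$ \emph{thin} if
\begin{equation}\label{thin}
\int_1^\infty e^{-Ct\phi(t)}\,\frac{dt}{t}=\infty\qquad\text{for every }C>0 .
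\end{equation}
Every such $\phi$ which is $o\big((\log\log t)/t\big)$ is thin, while $c(\log\log t)/t$ is not thin for any $c>0$. Our main result, Theorem \ref{main}, is that the Roller boundary is the Poisson boundary whenever the function
$$t\longmapsto \mu\Big\{g : \log\log\frac1{\mu(g)}>t\Big\}$$
is thin. For finitely generated $G$ the same holds with the logarithm of the word length in place of $\log\log(1/\mu(g))$. For comparison, finite entropy asks that $\log(1/\mu(g))$ itself be integrable. The complex may be reducible and need not be locally finite, and properness may be relaxed to weak acylindricity. As far as we know, the result is new already for free groups, and for lattices in general products of trees it is new already in finite entropy.

We then show that \eqref{thin} is exactly the right condition, for each of the groups in the theorem of Nevo and Sageev. Namely, the bound $\phi$ on either tail forces maximality \emph{if and only if} $\phi$ is thin (Corollary \ref{iff}).

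Maximality rests on a geometric fact. If the position of the walk lies in a finite set $A$, then with definite probability the limit point narrows it down to a list whose length is a power of $\log|A|$, whatever the diameter of $A$. The proof adapts to halfspaces the count of light edges in the heavy path decomposition of a tree, due to Sleator and Tarjan \cite{ST}. Our counterexamples are obtained by stopping a finitely supported walk, an idea we take from \cite{CF}, and they use record increments in the manner of \cite{FHTV} and \cite{EK}. The new ingredient, which yields the exact threshold, is to make the length of each long increment a randomly chosen function of its beginning.

\section{Basics on CAT(0) cube complexes}

\subsection{Halfspaces and ultrafilters}
We refer to \cite{CS}, \cite{F} and \cite{NS} for background. Throughout, $X$ is a CAT(0) cube complex of finite dimension $D$ with countably many cubes, and $o$ is a base vertex. The distance $d$ between two vertices is the number of hyperplanes separating them, and geodesics are edge paths.

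Let $\cU=\cU(X)$ be the Roller compactification, that is, the compact metrizable space of ultrafilters on the halfspaces. The vertices are dense in $\cU$. We identify a halfspace $\fh$ with the clopen subset of $\cU$ that it defines, and write $\fh^*$ for its complement. We say that $\fh$ \emph{splits} a set if both $\fh$ and $\fh^*$ meet that set. Thus $\fh$ and $\fk$ are transverse when $\fh$ splits both $\fk$ and $\fk^*$. A pairwise transverse family has at most $D$ members.

\subsection{Products and strong separation}
There is a canonical decomposition $X=X_1\times\dots\times X_r$ into irreducible factors, which are permuted by the automorphisms of $X$ \cite{CS}. We have $\cU=\prod\cU(X_i)$. Each halfspace belongs to one factor, and halfspaces of different factors are transverse.

\begin{definition}{\bf Separated chains, regular points.}
\begin{enumerate}
\item Halfspaces $\fa\subsetneq\fb$ are \emph{strongly separated} if no halfspace of their factor is transverse to both. Equivalently, no halfspace of their factor splits both $\fa$ and $\fb^*$.
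\item A \emph{separated chain} is a descending sequence of halfspaces in which consecutive members, and hence any two members, are strongly separated.
\item A point of $\cU$ is \emph{regular} if, for each factor, it lies in all members of some infinite separated chain of that factor.
\end{enumerate}
\end{definition}

Strong separation persists if $\fa$ is shrunk or $\fb$ is enlarged. Note also that a vertex lies in only finitely many members of an infinite descending chain.

\begin{lemma}\label{basic}
Let $X$ be irreducible.
\begin{enumerate}
\item If $\xi$ lies in all members of an infinite separated chain $(\fh_n)$, then every halfspace $\fk$ containing $\xi$ contains $\fh_n$ for large $n$. In particular, such chains for two distinct points are eventually disjoint.
\item If $\fa\subset\fb$ are strongly separated, then all vertices of $\fb^*$ have the same nearest vertex in $\fa$.
\end{enumerate}
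\end{lemma}

\begin{proof}
(1) Choose one vertex in $\fk$ and one in $\fk^*$. For large $n$ both lie in $\fh_n^*$. Then $\fk$ splits $\fh_n^*$, so it does not split $\fh_{n+1}$. As $\xi\in\fk\cap\fh_{n+1}$, we get $\fh_{n+1}\subset\fk$.

(2) A vertex and its nearest vertex in the convex set $\fa$ lie on the same side of every halfspace which splits $\fa$. A halfspace separating the projections of two vertices of $\fb^*$ would therefore split both $\fa$ and $\fb^*$.
\end{proof}

\subsection{Group actions}
Let a countable group $G$ act on $X$ by automorphisms. The action is \emph{essential} if each halfspace contains points of $Go$ arbitrarily far from its complement. It is \emph{non-elementary} if there is no finite orbit in $X$ or in its visual boundary. Both properties pass to subgroups of finite index. The action is \emph{weakly acylindrical} if there is $R_0$ such that any two vertices at distance at least $R_0$ have finite common stabilizer. This holds whenever vertex stabilizers are finite, and so for every proper action.

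\begin{theorem}\label{flip}{\bf Flipping and double skewering} \cite{CS}.
Let the action be essential and non-elementary. For each halfspace $\fh$ there is $g\in G$ with $g\fh\subset\fh^*$. For each pair $\fk\subsetneq\fh$ there is $g\in G$ with $g\fh\subsetneq\fk$. Moreover, $G$ contains a non-abelian free group.
\end{theorem}

Applying flipping to subgroups of finite index, we see that such an action has no finite orbit in $\bigsqcup_i\cU(X_i)$.

\begin{remark}\label{setting}
Assuming essentiality loses nothing. A non-elementary action has an invariant essential core \cite[Prop.~3.5]{CS}, after subdivision if necessary, and our other hypotheses pass to the core.

The actions considered in \cite{NS} are proper and cocompact, on an essential locally finite complex with no Euclidean factor. They are essential and non-elementary. Indeed, the cocompact form of the Flipping Lemma (see \cite[\S 2]{NS}) shows that every subgroup of finite index flips every halfspace. A CAT(0) ray goes arbitrarily deep into some halfspace $\fh$, and an element with $g\fh\subset\fh^*$ cannot fix its endpoint.
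\end{remark}

\subsection{The stationary measure}
A probability measure $\mu$ on $G$ is \emph{generating} if its support generates $G$ as a semigroup. We write $w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. The next theorem requires no moment or entropy condition.

\begin{theorem}\label{FLM}{\bf Convergence} \cite{F}, \cite{FLM1}.
Let the action be essential and non-elementary, and let $\mu$ be generating. Then $w_no$ converges almost surely in $\cU$ to a regular point $\xi$. The law $\nu$ of $\xi$ is the unique $\mu$-stationary probability measure on $\cU$, and $(\cU,\nu)$ is a $\mu$-boundary with boundary variable $\xi$.
\end{theorem}

The marginals of $\nu$ on the spaces $\cU(X_i)$ have no atoms. Indeed, their sum is a finite stationary measure on $\bigsqcup_i\cU(X_i)$, and its atoms of maximal mass would form a finite invariant set.

\section{General boundary theory}

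This section contains two probabilistic facts, in which the complex plays no role.

\subsection{Conditional probabilities}
Let $(\Pi,\lambda)$ be the Poisson boundary of a generating measure $\mu$, and let $\eta\in\Pi$ be the boundary point of the walk. Up to null sets, $\eta$ generates the events invariant under the time shift $(w_n)\mapsto(w_{n+1})$. The map sending $F\in L^\infty(\Pi)$ to the harmonic function $g\mapsto\int F\,dg\lambda$ is injective.

A $\mu$-boundary $(B,\nu)$ is an equivariant factor of $(\Pi,\lambda)$. Its boundary variable $\xi$, the image of $\eta$, satisfies $\xi=w_n\cdot(\xi\circ\theta^n)$, where $\theta$ is the shift of the increments. Both $\lambda$ and $\nu$ are quasi-invariant, and
$$p_n^\xi(g):=\PP(w_n=g\mid\xi)=\mu^{*n}(g)\,\frac{dg\nu}{d\nu}(\xi).$$
The following is one direction of Kaimanovich's conditional entropy criterion \cite{K}. We arrange the proof so that finite entropy is not used.

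\begin{proposition}\label{decay}
If $(B,\nu)$ is not the Poisson boundary, there is $\Delta>0$ such that almost surely $p_n^\xi(w_n)\le e^{-\Delta n}$ for all large $n$.
\end{proposition}

\begin{proof}
Put
$$Z=\frac{dg_1\lambda}{d\lambda}(\eta)\Big/\frac{dg_1\nu}{d\nu}(\xi).$$
Given $g_1=g$, the law of $\eta$ is $g\lambda$, and so $\EE(1/Z)=1$. We have $\log Z\ge1-1/Z$, with equality only at $Z=1$. Hence $\EE\log Z$ is well defined in $[0,\infty]$, and it vanishes only if $Z=1$ almost surely. By the cocycle identity,
\begin{equation}\label{cocycle}
\prod_{i=0}^{n-1}Z\circ\theta^i=\frac{p_n^\eta(w_n)}{p_n^\xi(w_n)} .
\end{equation}

Suppose that $Z=1$ almost surely. As $\mu$ is generating, \eqref{cocycle} gives $\frac{dg\lambda}{d\lambda}(\eta)=\frac{dg\nu}{d\nu}(\xi)$ almost surely, for all $g\in G$. Then each $F\in L^\infty(\Pi)$ defines the same harmonic function as its conditional expectation on $B$, so that $B=\Pi$. This is excluded, and therefore $\EE\log Z>0$. Take $0<\Delta<\EE\log Z$. By the ergodic theorem, \eqref{cocycle} eventually exceeds $e^{\Delta n}$, and $p_n^\eta\le1$.
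\end{proof}

\subsection{Thin tails}
For $2^j\le t\le2^{j+1}$ we have $2^j\phi(2^{j+1})\le t\phi(t)\le2^{j+1}\phi(2^j)$. Hence $\phi$ is thin if and only if
\begin{equation}\label{dyadic}
\sum_j\exp\big(-C2^j\phi(2^j)\big)=\infty\qquad\text{for every }C>0.
\end{equation}
The next lemma is a form of Klass's test for partial maxima \cite{Kl}. We include a short proof.

\begin{lemma}\label{maxima}
Let $Y_1,Y_2,\dots$ be independent and identically distributed, with $\phi(t)=\PP(Y_1>t)$ thin. For every $\epsilon>0$, with positive probability $\max_{i\le n}Y_i\le\epsilon n$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Fix an integer $C>1/\epsilon$. Let $E_j$ be the event that $Y_i\le2^j$ for all $i\le C2^j$, and let $x_j=\PP(E_j)$. For large $j$ we have $x_j\ge\exp(-2C2^j\phi(2^j))$, so $\sum x_j=\infty$. For $i<j$ and $s=2^{i-j}$,
$$\PP(E_i\cap E_j)=x_i\,x_j^{1-s}\le x_i\big(e\,x_j+e^{1-1/s}\big),$$
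as one sees by distinguishing whether or not $x_j\ge e^{-1/s}$. Thus
$$\sum_{i,j\le J}\PP(E_i\cap E_j)\le e\Big(\sum_{j\le J}x_j\Big)^2+O\Big(\sum_{j\le J}x_j\Big).$$
By the Kochen--Stone lemma, infinitely many $E_j$ occur with probability at least $1/e$.
\end{proof}

\section{Sectors and a covering theorem}

The goal of this section is the following statement. Recall that $r$ is the number of irreducible factors of $X$.

\begin{theorem}\label{cover}{\bf Covering theorem.}
Let $G$ act essentially, non-elementarily and weakly acylindrically on $X$, and let $\nu$ be the stationary measure of a generating measure. There are $c,C>0$ with the following property. For every non-empty finite set $A\subset G$ one can choose clopen sets $S_g\subset\cU$, $g\in A$, with $\nu(S_g)\ge c$ and
$$\#\{g\in A:\xi\in gS_g\}\le C(1+\log|A|)^{2r}\qquad\text{for all }\xi\in\cU .$$
\end{theorem}

Each $S_g$ will be a sector, cut out by one halfspace from each factor. We first count halfspaces, and then recover group elements from them.

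\subsection{Light halfspaces}
A \emph{facing system} of size $N$ is a family of strongly separated pairs $\fa_j\subset\fb_j$, $1\le j\le N$, all in one factor, with the $\fb_j$ pairwise disjoint. Given such a system and a non-empty finite set $A\subset G$, let $W(\fh)$ be the number of distinct halfspaces of the form $g\fa_j$, with $g\in A$ and $j\le N$, that are contained in $\fh$.

We say that $j$ is \emph{light} for $g\in A$ if $o\notin g\fb_j$ and there is $l\ne j$ with
$$o\notin g\fb_l\qquad\text{and}\qquad W(g\fa_l)\ge W(g\fa_j).$$
In that case we call $g\fa_j$ a light halfspace. For each $g$, at most two indices fail to be light. Indeed, at most one $g\fb_j$ contains $o$, and among the remaining indices only a unique maximizer of $W(g\fa_j)$ can fail.

\begin{lemma}\label{light}
Let $M$ be the largest of the distances between the vertex sets of two of the $\fa_j$. Every $\xi\in\cU$ lies in at most $DM(1+\log_2(N|A|))$ light halfspaces.
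\end{lemma}

\begin{proof}
Let $\fh_0\subsetneq\dots\subsetneq\fh_M$ be light halfspaces. We claim that $W(\fh_M)\ge2W(\fh_0)$.

Write $\fh_0=g\fa_j$ with $j$ light for $g$, and let $l$ be as in the definition. Each $\fh_i$ lies in the factor of $\fh_0$, contains $g\fa_j$ and misses $o$. Both $g\fa_j$ and $o$ lie in $(g\fb_l)^*$, so $\fh_i$ splits $(g\fb_l)^*$. By strong separation it does not split $g\fa_l$. Hence it either contains $g\fa_l$ or separates $g\fa_j$ from $g\fa_l$. At most $M$ of the $\fh_i$ do the latter. So $\fh_M$ contains the two disjoint halfspaces $g\fa_j$ and $g\fa_l$, and
$$W(\fh_M)\ge W(g\fa_j)+W(g\fa_l)\ge2W(\fh_0).$$

On light halfspaces $1\le W\le N|A|$. By the claim, a nested family of them has at most $M(1+\log_2(N|A|))$ members. Two halfspaces which contain $\xi$ and miss $o$ are nested or transverse. By Dilworth's theorem, the light halfspaces containing $\xi$ are thus the union of $D$ nested families.
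\end{proof}

\subsection{Proof of Theorem \ref{cover}}
Let $N=4r+1$. Since the marginals of $\nu$ have no atoms, there are regular points $\xi_1,\dots,\xi_N$ in the support of $\nu$ whose coordinates in each factor are pairwise distinct. Let $\fh^{ij}_1\supset\fh^{ij}_2\supset\cdots$ be a separated chain of the factor $X_i$ containing $\xi_j$. By Lemma \ref{basic}(1) we may assume that, for each $i$, the halfspaces $\fh_1^{i1},\dots,\fh_1^{iN}$ are pairwise disjoint. For $n\ge2$ put
$$S_j^n=\bigcap_{i=1}^r\fh_n^{ij},\qquad S_j^-=\bigcap_{i=1}^r(\fh_1^{ij})^* .$$
By Lemma \ref{basic}(2), applied in each factor, all vertices of $S_j^-$ have the same nearest vertex $v_j^n$ in $S_j^n$. Fix $n$ so large that $d(v_j^2,v_j^n)\ge R_0$ for all $j$. Each $S_j^n$ is a neighborhood of $\xi_j$, so $c=\min_j\nu(S_j^n)$ is positive.

We now have $2r$ facing systems, namely $(\fh_2^{ij}\subset\fh_1^{ij})_j$ and $(\fh_n^{ij}\subset\fh_1^{ij})_j$ for $i\le r$. Let $A$ be given. Since $N>4r$, for each $g\in A$ we can choose an index $j=j(g)$ which is light for $g$ in all these systems. Set $S_g=S^n_{j(g)}$.

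Fix $\xi$. If $\xi\in gS_g$ and $j=j(g)$, then the $2r$ light halfspaces $g\fh_2^{ij}$ and $g\fh_n^{ij}$ all contain $\xi$. By Lemma \ref{light}, there are $O\big((1+\log|A|)^{2r}\big)$ possibilities for the triple $(j,gS_j^2,gS_j^n)$. Lightness also gives $o\in gS_j^-$. Hence $gv_j^2$ and $gv_j^n$ are the vertices of $gS_j^2$ and $gS_j^n$ nearest to $o$, and they are determined by the triple. So the triple determines $g$ up to the common stabilizer of $v_j^2$ and $v_j^n$, which is one of $N$ fixed finite groups. \qed

\section{Maximality of the boundary}

We now come to the main result. When $G$ is finitely generated, $\|g\|$ denotes a word length.

\begin{theorem}\label{main}{\bf Maximality.}
Let a countable group $G$ act essentially, non-elementarily and weakly acylindrically (for instance, properly) on a finite-dimensional CAT(0) cube complex $X$. Let $\mu$ be a generating measure, with stationary measure $\nu$. Assume one of the following.
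\begin{enumerate}
\item The function $t\mapsto\mu\{g:\log\log(1/\mu(g))>t\}$ is thin.
\item $G$ is finitely generated and the function $t\mapsto\mu\{g:\log\|g\|>t\}$ is thin.
\end{enumerate}
Then $(\cU(X),\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{theorem}

We deduce this from a statement valid for all generating measures: the boundary can fail to be maximal only if the walk spreads at a doubly exponential rate.

\begin{theorem}\label{spread}
Let the action be as in Theorem \ref{main}, and let $\mu$ be a generating measure for which $(\cU,\nu)$ is not the Poisson boundary. There is $\delta>0$ such that, for any finite sets $A_n\subset G$ with $|A_n|\le\exp(e^{\delta n})$ for large $n$, almost surely $w_n\in A_n$ for only finitely many $n$.
\end{theorem}

\begin{proof}
Take $\Delta$ from Proposition \ref{decay} and put $\delta=\Delta/(4r)$. Apply Theorem \ref{cover} to $A_n$ to obtain sets $S_{n,g}$, and let
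$$Q_n(\xi)=\{g\in A_n:\xi\in gS_{n,g}\}.$$
Then $|Q_n(\xi)|=O(e^{\Delta n/2})$ uniformly in $\xi$. Conditioning on $\xi$, we get
$$\PP\big(w_n\in Q_n(\xi)\text{ and }p_n^\xi(w_n)\le e^{-\Delta n}\big)=O(e^{-\Delta n/2}).$$
By the Borel--Cantelli lemma and Proposition \ref{decay}, almost surely $w_n\in Q_n(\xi)$ for only finitely many $n$.

Now fix $m$, and let $\tau$ be the first time $n\ge m$ with $w_n\in A_n$. Given $\tau=n$ and $w_n=g$, the point $g^{-1}\xi=\xi\circ\theta^n$ has law $\nu$. So $g\in Q_n(\xi)$ with conditional probability $\nu(S_{n,g})\ge c$. Therefore
$$c\,\PP(w_n\in A_n\text{ for some }n\ge m)\le\PP(w_n\in Q_n(\xi)\text{ for some }n\ge m),$$
and the right side tends to $0$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the boundary is not maximal, and take $\delta$ from Theorem \ref{spread}. In case (1) let
$$Y_i=\log\log(1/\mu(g_i)),\qquad A_n=\{g:\mu^{*n}(g)\ge\exp(-ne^{\delta n/2})\}.$$
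In case (2) let $Y_i=\log\|g_i\|$, and let $A_n$ be the ball of radius $ne^{\delta n/2}$. In both cases $|A_n|\le\exp(e^{\delta n})$ for large $n$, and $\max_{i\le n}Y_i\le\delta n/2$ implies $w_n\in A_n$. By Lemma \ref{maxima} this happens infinitely often with positive probability, contradicting Theorem \ref{spread}.
\end{proof}

The tail of an integrable random variable is $o(1/t)$, hence thin. This gives the following.

\begin{corollary}\label{cases}
For an action as in Theorem \ref{main} and a generating measure $\mu$, the space $(\cU,\nu)$ is the Poisson boundary in each of the following cases.
\begin{enumerate}
\item $\sum_g\mu(g)\log^+\log(1/\mu(g))<\infty$. This includes all measures of finite entropy.
\item $G$ is finitely generated and $\sum_g\mu(g)\log^+\|g\|<\infty$.
\end{enumerate}
\end{corollary}

In the setting of \cite{NS}, uniqueness forces $\nu$ to be carried by the compact invariant set $B(X)\subset\cU$ constructed there. Thus $(B(X),\nu)$ is the Poisson boundary for all the measures of Theorem \ref{main}.

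\section{Sharpness of the tail condition}

In this section $G$ acts properly and cocompactly on a locally finite, essential, irreducible, non-Euclidean complex $X$. By Remark \ref{setting}, the preceding results apply. Our aim is the following converse.

\begin{theorem}\label{sharp}{\bf Sharpness.}
Let $\phi:[1,\infty)\to[0,1]$ be non-increasing and not thin. There is a generating measure $\mu$ on $G$ such that, for all large $t$,
\begin{equation}\label{tails}
\mu\{g:\log\|g\|>t\}\le\phi(t),\qquad\mu\{g:\log\log(1/\mu(g))>t\}\le\phi(t),
\end{equation}
and $(\cU,\nu)$ is not the Poisson boundary of $(G,\mu)$.
\end{theorem}

Together with Theorem \ref{main}, this determines which tail bounds guarantee maximality.

\begin{corollary}\label{iff}
Let $\phi:[1,\infty)\to[0,1]$ be non-increasing, and fix either of the two inequalities in \eqref{tails}. The Roller boundary is the Poisson boundary of every generating measure satisfying that inequality for large $t$ if and only if $\phi$ is thin.
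\end{corollary}

The proof of Theorem \ref{sharp} is completed in \S\ref{final}. We write $|g|=d(o,go)$, which is comparable to $\|g\|$ up to multiplicative and additive constants. Fix $C_0$ such that
\begin{equation}\label{growth}
\#\{g:d(y,go)\le R\}\le e^{C_0(R+1)}\qquad\text{for all vertices $y$ and all }R\ge0 .
\end{equation}

For $\xi$ in the Roller boundary, list the halfspaces which contain $\xi$ and miss $o$ in order of their distance from $o$, breaking ties by a fixed enumeration. Each halfspace comes before those it contains. Crossing them in this order therefore defines a geodesic ray $\rho=\rho_\xi$, which starts at $\rho(0)=o$, converges to $\xi$, and depends measurably on $\xi$.

\subsection{A walk which follows geodesics}
We need a finitely supported walk with good tracking properties at stopping times. Estimates of this kind are familiar from \cite{Si}, \cite{MT} and \cite{Go}. We give a direct cubical proof of the version required.

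For a set $Y$ of one or two vertices, let $\Phi_Y(x)$ be the maximal length of a separated chain whose members contain the vertex $x$ and miss $Y$. The function $\Phi_Y$ is $1$-Lipschitz and vanishes on $Y$.

\begin{lemma}\label{drift}
There is a finitely supported generating measure $\kappa$, with $\kappa(e)>0$, such that $\sum_s\kappa(s)\Phi_Y(so)\ge\Phi_Y(o)+1$ for all $Y$.
\end{lemma}

\begin{proof}
Strongly separated pairs exist, since regular points do. Double skewering then gives $\alpha\in G$ and $\fh$ such that $(\alpha^n\fh)_{n\ge0}$ is a separated chain. Let $\zeta\in\cU$ lie in all its members, and let $N=4|\alpha|+4$. The orbit of $\zeta$ is infinite, so there are $\gamma_1,\dots,\gamma_N\in G$ with the points $\gamma_j\zeta$ distinct. Replacing $\fh$ by some $\alpha^n\fh$, we may assume by Lemma \ref{basic}(1) that the $\gamma_j\fh$ are pairwise disjoint and miss $o$. Choose $\beta\in G$ with $\beta o\in\fh$, and put
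$$s_j=\gamma_j\alpha^J\beta,\qquad R=\max_jd(o,\gamma_j\alpha\fh).$$

Let $Y$ be given. For all but at most two indices $j$, the halfspace $\gamma_j\fh$ misses $Y$. Take such a $j$, and a chain realizing $\Phi_Y(o)$. Each member of the chain splits $(\gamma_j\fh)^*$, so it does not split $\gamma_j\alpha\fh$. Hence all but at most $R$ members contain $\gamma_j\alpha\fh$. These members, followed by $\gamma_j\alpha^2\fh,\dots,\gamma_j\alpha^J\fh$, form a separated chain. So
$$\Phi_Y(s_jo)\ge\Phi_Y(o)+J-1-R.$$
For the other indices, $\Phi_Y(s_jo)\ge\Phi_Y(o)-J|\alpha|-O(1)$. The average gain over all $j$ is thus at least $J/2-O(1)$, uniformly in $Y$, and it exceeds $2$ for large $J$. Let $\kappa$ be the uniform measure on the $s_j$, mixed with a small multiple of the uniform measure on a finite symmetric generating set containing $e$.
\end{proof}

Let $(z_i)$ be the $\kappa$-walk, $(\cF_i)$ its filtration, $\xi$ its limit and $\nu$ the law of $\xi$. Let $\Lambda$ be the maximum of $|s|$ on the support of $\kappa$. By equivariance, $\Phi_Y(z_io)-i$ is a submartingale with bounded increments, for every $Y$. Put
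$$B(i,t)=\big\{\Phi_{\{o,z_io\}}(z_{i+t}o)\le\Lambda+4\big\},\qquad T_i=1+\max\{t\ge0:B(i,t)\text{ occurs}\}.$$
Azuma's inequality gives $C,c>0$ such that, for every finite stopping time $\tau$,
\begin{equation}\label{azuma}
\PP\big(B(\tau,t)\mid\cF_\tau\big)\le Ce^{-ct}.
\end{equation}
In particular the $T_i$ are almost surely finite. Azuma's inequality also shows that almost surely $|z_i|\ge\Phi_{\{o\}}(z_io)\ge i/2$ for large $i$.

\begin{lemma}\label{track}
The ray $\rho_\xi$, and every geodesic from $o$ to $z_no$ with $n\ge i$, pass within $2\Lambda T_i$ of $z_io$. Consequently
\begin{equation}\label{trackeq}
d\big(z_io,\rho(|z_i|)\big)\le4\Lambda T_i,\qquad 0\le|z_i|+d(z_io,z_no)-|z_n|\le4\Lambda T_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $t=T_i$ and $Y=\{o,z_io\}$, and let $\fh_1\supset\fh_2\supset\cdots$ be a chain realizing $\Phi_Y(z_{i+t}o)$. We claim that $z_no\in\fh_3$ for all $n\ge i+t$, and hence that $\xi\in\fh_3$.

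Otherwise $z_no\in\fh_3$ and $z_{n+1}o\notin\fh_3$ for some $n\ge i+t$. There is a separated chain of length $\Lambda+5$ containing $z_no$ and missing $Y$. At most $\Lambda$ of its members miss $z_{n+1}o$, and at most one is transverse to $\fh_3$. Any other member $\fk$ meets both $\fh_3$ and $\fh_3^*$, and $o\in\fk^*\cap\fh_3^*$. It follows that $\fk\supset\fh_3$. Substituting four such members for $\fh_1,\fh_2,\fh_3$ lengthens the first chain, which is impossible. This proves the claim.

The first assertion of the lemma is trivial for $n<i+t$. In the other cases the geodesic starts in $\fh_1^*$ and reaches $\fh_3$. Let $y$ be its first vertex in $\fh_2$. Let $y'$ be the first vertex in $\fh_2$ of a geodesic from $z_io$ to $z_{i+t}o$. A halfspace $\fk$ separating $y$ from $y'$ also separates their predecessors, so it splits both $\fh_2$ and $\fh_2^*$. It therefore splits neither $\fh_1^*$ nor $\fh_3$. These two sets cannot lie on the same side of $\fk$, since by convexity $y$ and $y'$ would then lie on that side too. So $\fk$ separates $z_io$ from $z_{i+t}o$. Thus $d(y,y')\le\Lambda t$, and $d(y,z_io)\le2\Lambda t$. The triangle inequality now gives \eqref{trackeq}.
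\end{proof}

From now on we use the scales
$$t_k=4^k,\qquad m_k=t_k^2,\qquad N_k=2^{t_k},$$
so that $N_{k-1}^2=N_k^{1/2}$. The next lemma says that a typical ray does not repeat itself.

\begin{lemma}\label{norepeat}
For $\nu$-almost every $\xi$ and all large $k$, there are no $g\in G$ and integers $x,x'\ge0$ with $x+m_k\le x'\le N_k^3$ such that
$$d\big(g\rho(x),\rho(x')\big)\le t_k\qquad\text{and}\qquad d\big(g\rho(x+m_k),\rho(x'+m_k)\big)\le t_k .$$
\end{lemma}

\begin{proof}
All implied constants here are deterministic. Let $i(x)$ be the first time that $|z_i|\ge x$. By \eqref{azuma} and the Borel--Cantelli lemma, almost surely $T_i=O(\log i)$ for large $i$. Using \eqref{trackeq} we get, almost surely for large $k$,
$$i(x)\le N_k^4\quad\text{and}\quad d\big(z_{i(x)}o,\rho(x)\big)=O(t_k)\qquad\text{for all }x\le N_k^3+m_k .$$

Suppose that $g,x,x'$ exist. Let $i_1\le i_2\le i_3\le i_4$ be the values of $i(\cdot)$ at $x$, $x+m_k$, $x'$, $x'+m_k$. Then $i_4-i_3\ge m_k/\Lambda-1$, and
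\begin{equation}\label{repeat}
z_{i_3}^{-1}z_{i_4}=a\,z_{i_1}^{-1}z_{i_2}\,b ,
\end{equation}
where $a=z_{i_3}^{-1}gz_{i_1}$ and $b=z_{i_2}^{-1}g^{-1}z_{i_4}$ satisfy $|a|,|b|=O(t_k)$.

By \eqref{growth} there are $e^{O(t_k)}$ choices of $i_1,\dots,i_4,a,b$. For each fixed choice, the two sides of \eqref{repeat} are independent. As $G$ is non-amenable, $\max_g\kappa^{*n}(g)$ decays exponentially by Kesten's theorem. So each choice satisfies \eqref{repeat} with probability $O(e^{-c't_k^2})$, for some $c'>0$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Construction of the measure}
Since $\phi$ is not thin, the series \eqref{dyadic} converges for some $C$. In particular $t\phi(t)\to\infty$. The series still converges when $\phi$ is replaced by $\psi(t)=\min(\phi(t),t^{-1/2})$. For $k\ge1$ put
$$r_k=\tfrac12\psi(t_{k+1})+t_k^{-2}.$$
Then $r_k\le2^{-k}$, and there is an integer $A$ with
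\begin{equation}\label{records}
\sum_k\exp(-At_kr_k)<\infty .
\end{equation}
Let $k_0$ be a large integer, to be fixed in \S\ref{goodpaths}. Define a distribution on the set of \emph{types} $\{0,1\}\cup\{k\ge k_0\}$ by
$$p_k=r_k-r_{k+1}\quad(k\ge k_0),\qquad p_1=2^{-k_0},\qquad p_0=1-p_1-r_{k_0}.$$
For $k\ge k_0$ we have $\frac12t_k^{-2}\le p_k\le2^{-k}$.

Let $f=(f_k)_{k\ge k_0}$ be any functions $f_k:G\to\{1,\dots,N_k\}$. Draw independent types $k_1,k_2,\dots$ with law $(p_k)$, independently of $(z_i)$. We use them to cut the walk $(z_i)$ into consecutive \emph{steps}, each made of at most two \emph{moves}. Each move has a \emph{nominal length} $L$. A move with $L\ge1$ follows $(z_i)$ until the displacement $u\in G$ since the start of the move first satisfies $|u|\ge L$.
\begin{itemize}
\item A step of type $0$ has no moves.
\item A step of type $1$ is one move of nominal length $0$, consisting of a single increment of $(z_i)$.
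\item A step of type $k\ge k_0$ is a move of nominal length $m_k$, with displacement $u$ say, followed by a move of nominal length $N_kf_k(u)$. We call $u$ the \emph{key} of the step.
\end{itemize}
By the strong Markov property, the positions $w_n$ after $n$ steps form a random walk. Let $\mu=\mu_f$ be its step distribution. It is generating, since $\mu\ge p_1\kappa$. The limit of $w_no$ is $\xi$, so the $\mu$-stationary measure is $\nu$. Note that $\xi$ is independent of the types.

\begin{lemma}\label{taillemma}
If $k_0$ is large, then $\mu_f$ satisfies \eqref{tails} for large $t$, whatever the choice of $f$.
\end{lemma}

\begin{proof}
A step of type $k\ge k_0$ has displacement $|g|\le m_k+N_k^2+2\Lambda\le e^{2t_k}$. So for large $t$,
$$\mu\{g:|g|>e^{t/2}\}\le\sum_{k:\,t_{k+1}>t}p_k\le\tfrac12\phi(t)+16t^{-2}.$$
This bounds the first tail. By \eqref{growth}, the elements with $|g|\le e^{t/2}$ and $\mu(g)<\exp(-e^t)$ have total mass at most $t^{-2}$ for large $t$. Hence both tails are at most $\frac12\phi(t)+17t^{-2}$, which is at most $\phi(t)$ for large $t$.
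\end{proof}

\subsection{Good paths}\label{goodpaths}
Fix $\xi$ and $f$. A \emph{path} is a finite sequence of steps starting at $e$, with types, keys and nominal lengths related as above, but in which a move from $w$ may end at an arbitrary $w'\in G$. The \emph{error} of such a move, of nominal length $L$, is
$$R=d\big(w'o,\rho_\xi(|w|+L)\big).$$
By the triangle inequality,
\begin{equation}\label{error}
\big||w'|-|w|-L\big|\le R,\qquad d\big(w'o,\rho(|w'|)\big)\le2R .
\end{equation}
The \emph{cost} of a path is the sum of $\log(1/p_k)$ over the types $k$ of its steps, plus the sum of $(C_0+1)(R+1)$ over the errors $R$ of its moves.

\begin{definition}{\bf Good paths.}
A path is \emph{good} if each non-empty initial sequence of its steps, with largest type $k$ say, has cost at most $t_k/4$, and the next step, if there is one, has type at most $5k$. We denote by $\cP_K=\cP_K(\xi,f)$ the set of good paths whose first step has type $K$.
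\end{definition}

The steps of the walk form paths, and we want these to be good. We first bound their errors.

\begin{lemma}\label{average}
Fix $f$ and a sequence of types, infinitely many of them non-zero. The errors $R_1,R_2,\dots$ of the successive moves of the walk satisfy
$$\EE\,\sup_{q\ge1}\frac1q\sum_{j=1}^q(R_j+1)\le C_1,$$
where $C_1$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
The moves are delimited by stopping times $0=\tau_0<\tau_1<\cdots$. A move of nominal length $L$ has displacement $L\le|u|\le L+\Lambda$. So \eqref{trackeq} gives
$$R_j\le4\Lambda(T_{\tau_{j-1}}+T_{\tau_j})+\Lambda .$$
Also $T_i\le\sum_{t\ge0}(t+1)\mathbf 1_{B(i,t)}$. Fix $t$, and divide the indices $j$ into residue classes modulo $t+1$. The event $B(\tau_j,t)$ belongs to $\cF_{\tau_{j+t+1}}$. By \eqref{azuma}, the indicators of these events within one class are stochastically dominated by independent Bernoulli variables of mean $\min(1,Ce^{-ct})$. By the $L^2$ maximal inequality, the supremum of their averages has expectation at most $2C^{1/2}e^{-ct/2}$. The lemma follows, since $\sum_t(t+1)^2e^{-ct/2}<\infty$.
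\end{proof}

Put $\chi(k)=\log(1/p_k)+40C_1(C_0+1)\mathbf 1_{k\ne0}$. The bounds on the $p_k$ show that $\sum_kp_k\chi(k)\to0$ as $k_0\to\infty$. We now fix $k_0$ so large that Lemma \ref{taillemma} applies and
\begin{equation}\label{small}
\sum_kp_k\chi(k)<\frac1{32A}.
\end{equation}

\begin{lemma}\label{good}
For all large $K$ and all $f$, conditionally on $k_1=K$, with probability at least $0.9$ the first $n$ steps of the walk form a path in $\cP_K$ for every $n\ge1$.
\end{lemma}

\begin{proof}
By Lemma \ref{average} and Markov's inequality, with probability at least $0.95$ the cost of the first $n$ steps is at most $\sum_{i\le n}\chi(k_i)$, for all $n$.

Let $M_n=\max(k_2,\dots,k_n)$. By \eqref{records}, almost surely $M_{At_k+1}\ge k$ for large $k$. Hence $t_{M_n}\ge n/(4A)$ for large $n$. Next, the probability that the first of $k_2,k_3,\dots$ to exceed $k$ also exceeds $5k$ is $r_{5k+1}/r_{k+1}\le8\cdot2^{-k}$, which is summable. By these two facts, \eqref{small} and the law of large numbers, there is $n_0$ such that with probability at least $0.99$,
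$$\sum_{i=2}^n\chi(k_i)\le t_{M_n}/8\quad\text{and}\quad k_{n+1}\le5M_n\qquad\text{for all }n\ge n_0 .$$
For large $K$, with probability at least $0.99$ we also have $\sum_{i=2}^{n_0}\chi(k_i)\le t_K/8$ and $M_{n_0}\le K$. Finally, $\chi(K)=O(K)$ is at most $t_K/8$ for large $K$. On the intersection of the three events, all initial paths of the walk are good.
\end{proof}

\subsection{Collisions}
We now choose $f$ at random, with all values $f_k(u)$ independent and uniform in $\{1,\dots,N_k\}$.

\begin{proposition}\label{collision}
For $\nu$-almost every $\xi$, the probability that some path in $\cP_K$ and some path in $\cP_{K+1}$ have the same endpoint tends to $0$ as $K\to\infty$.
\end{proposition}

\begin{proof}
Let $K$ be large, and in particular so large that Lemma \ref{norepeat} holds for $\xi$ and all $k\ge K$.

Consider a good path whose types are at most $k$, where $k\ge K$. It has at most $t_k/4$ moves, and its total error is at most $t_k/4$. Apart from the second moves of steps of type $k$, all nominal lengths are at most $N_k^{1/2}$. Let $S$ be the sum of $f_k(u)$ over the keys $u$ of its steps of type $k$. By \eqref{error}, its endpoint $w$ satisfies
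\begin{equation}\label{digits}
\big||w|-N_kS\big|\le t_kN_k^{1/2}<N_k/4 .
\end{equation}
In particular $|w|\le N_k^3$.

Call a pair $(\omega,\omega')\in\cP_K\times\cP_{K+1}$ a \emph{collision} if its endpoints satisfy $\big||w|-|w'|\big|\le N_k/2$, where $k$ is the largest type in the two paths. If there is a collision, choose one with the least total number of steps. By \eqref{digits} the two sums $S$ and $S'$ are equal. So both paths contain steps of type $k$.

\medskip\noindent{\bf Claim.} \emph{The keys of all the steps of type $k$ in $\omega$ and $\omega'$ are pairwise distinct.}\medskip

Let $v,v'$ be the starting points of two such steps. We first show that $\big||v|-|v'|\big|\ge m_k$. If the two steps are in the same path, this follows from \eqref{digits}. Otherwise consider the two initial paths which precede them. They are not both empty, since $\omega$ and $\omega'$ begin with different types. Let $k'\ge K$ be the largest type occurring in them. By goodness $k\le5k'$. Moreover $\big||v|-|v'|\big|>N_{k'}/2$: this follows from minimality if both initial paths are non-empty, and from \eqref{digits} if one is empty. As $K$ is large, $N_{k'}/2\ge m_{5k'}\ge m_k$, as required.

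Suppose now that both steps have the key $u$. By \eqref{error} and the bound on the errors, $vo$ and $vuo$ are within $t_k/2$ of $\rho(|v|)$ and $\rho(|v|+m_k)$ respectively. The same holds for $v'$. Assuming $|v|<|v'|$, the element $g=v'v^{-1}$ then contradicts Lemma \ref{norepeat}. This proves the claim.

\medskip
It remains to count. The \emph{code} of a path records its types and, for each move, the error $R$ and the rank of the endpoint among all elements giving that error, in a fixed enumeration of $G$. The rank is at most $e^{C_0(R+1)}$ by \eqref{growth}. The set of possible codes and their costs do not depend on $f$, and once $f$ is given a code determines at most one path. Since
$$\sum_{R\ge0}e^{C_0(R+1)}e^{-(C_0+1)(R+1)}<1,$$
the sum of $e^{-\mathrm{cost}}$ over the codes with a given number of steps is at most $1$. Each step costs at least $c_0=\min_j\log(1/p_j)>0$. So there are at most $(s/c_0)e^s$ non-empty codes of cost at most $s$.

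Fix $k>K$ and two codes of cost at most $t_k/4$, each containing a step of type $k$. Build the first path and then the second, move by move, revealing values of $f$ only when they are needed. Stop on reaching the key $u$ of the last step of type $k$ in the second path. If $u$ differs from all earlier keys of type $k$, then $f_k(u)$ is uniform and independent of what has been revealed, and at most one of its values gives $S=S'$. So the probability that the two codes define paths with distinct keys of type $k$ and with $S=S'$ is at most $1/N_k$.

By the claim, the probability of a collision is therefore at most
$$\sum_{k>K}\Big(\frac{t_k}{4c_0}\Big)^2e^{t_k/2}\,2^{-t_k}.$$
This tends to $0$, because $e^{1/2}<2$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}\label{final}
By Proposition \ref{collision}, dominated convergence and Fubini's theorem, for each large $K$ there is $f$ with the following property. Outside a set of $\xi$ of $\nu$-measure at most $0.1$, no path in $\cP_K$ has the same endpoint as a path in $\cP_{K+1}$. Fix such $K$ and $f$, with $K$ so large that Lemma \ref{good} applies to $K$ and $K+1$. The measure $\mu=\mu_f$ satisfies \eqref{tails} by Lemma \ref{taillemma}.

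Let $V(\xi)\subset G$ be the set of endpoints of the paths in $\cP_K(\xi,f)$, and consider the event
$$E=\{w_n\in V(\xi)\text{ for all large }n\}.$$
Since $\xi=\lim w_no$, this event depends only on the trajectory $(w_n)$, and it is invariant under the time shift. By Lemma \ref{good} and the choice of $f$,
$$\PP(E\mid k_1=K)\ge0.9,\qquad\PP(E\mid k_1=K+1)\le0.2 .$$
But $\xi$ is independent of $k_1$. Hence $E$ does not agree almost surely with any event determined by $\xi$, and $(\cU,\nu)$ is not the Poisson boundary. \qed

\begin{remark}
Theorem \ref{sharp} shows that thinness cannot be replaced in Theorem \ref{main} by any weaker tail bound, even for a single group of the kind considered in this section. Its proof uses irreducibility, through Lemmas \ref{drift} and \ref{track}. We do not know whether the converse also holds for each individual lattice in a product, for example for a simple lattice in a product of two trees.
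\end{remark}

\end{document}
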